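# Determining a Symmetric Space from its Laplace Spectrum

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** Simply connected compact symmetric spaces with the same Laplace spectrum are isometric. Without simple connectivity, even Lie groups with different Lie algebras can be isospectral.

## 0. Introduction

A simply connected compact symmetric space $M$ is a product of irreducible ones, each of which can be scaled independently. Its heat trace
$$Z_M(t)={\rm Tr}\,e^{-t\Delta}$$
is the product of the heat traces of the factors. We ask whether the factors can be recovered from the product. Gordon and Sutton [6] proved that a family of mutually isospectral compact symmetric spaces is finite, which leaves uniqueness open. Uniqueness is known within special classes, such as the homogeneous metrics on spaces of rank one [2] and the left-invariant metrics on ${\rm Sp}(n)$ [11]; see [12] for further results of this kind.

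Our main theorem is that $Z_M$ determines $M$ up to isometry among simply connected compact symmetric spaces. There is no restriction on the rank, on the number of factors, or on their sizes.

The heat invariants cannot prove this, since for a Lie group they record only the dimension, the volume and the scalar curvature. Nor is unique factorization a formal matter: the heat trace of ${\rm U}(3)$ is the product of those of ${\rm SU}(2)$ and ${\rm SO}(4)$.

We follow the strategy by which Larsen [10] recovers a semisimple Lie algebra from the degrees of its representations. He ranks the simple factors by an *efficiency*, which is a ratio of root counts. He then shows that the most efficient factors are visible in one-parameter families of highest weights, and identifies them from the polynomials that Weyl's dimension formula attaches to these families.

In his setting the efficiency governs divisibility by a large prime. In ours it governs the zeros of $Z_M(1/w)$. A closed geodesic of length $\ell$, lying in a $k$-dimensional family through a given point, contributes a term of relative size $w^{k/2}e^{-\ell^2w/4}$. This term can cancel the main term near the curve
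$${\rm Re}\,w=\frac{2k}{\ell^2}\log|w|.$$
The most efficient factors, those with $k/\ell^2$ largest, produce the outermost zeros. The zeros of a product are those of its factors, so these factors can be examined separately from the rest. Logarithmic strings of zeros created by a singularity are familiar from scattering theory [15], and our analytic input is the trace formula of Duistermaat and Guillemin [5].

In §1 we show that the shortest geodesics of an irreducible space are the most efficient, by a definite margin. In §2 we compute two terms of their contribution from Weyl's formula along the ray through the highest root. In §3 we check that these two terms determine the space. The main theorem is proved in §4.

In §5 we show that simple connectivity is needed. Among other things, Larsen's version of Gassmann's construction gives a semisimple group with two isospectral, non-isometric bi-invariant metrics. This answers negatively questions of Lauret [11, Question 1.1] and of Lauret and Rodríguez [12, §1], although not in the irreducible case, which is their main concern.

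## 1. Efficiency of closed geodesics

For the structure theory and classification of symmetric spaces we refer to [8]. Let $X=G/K$ be irreducible, compact and simply connected, of dimension $d$, with $G$ simply connected. Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$, let $\mathfrak a\subset\mathfrak p$ be maximal abelian, and let $W$ be the Weyl group.

We regard restricted roots $\alpha$ as vectors in $\mathfrak a$. The Jacobi operator of $\xi\in\mathfrak a$ has eigenvalue $\langle\alpha,\xi\rangle^2$ on a space of dimension $m_\alpha$. If $\delta$ is the highest root, the maximum of the sectional curvature is $|\delta|^2$. Until §4 we assume that $X$ is **normalized**, meaning that $|\delta|=1$.

Every root other than $\pm\delta$ has inner product $0$ or $\pm\frac12$ with $\delta$. Put
$$m_0=m_\delta,\qquad m_1=\sum_{\langle\alpha,\delta\rangle=1/2}m_\alpha,\qquad k=m_0+m_1.$$
The map $\alpha\mapsto\delta-\alpha$ permutes the roots in this sum and preserves multiplicities. The Ricci form is $\sum_{\alpha>0}m_\alpha\langle\alpha,\xi\rangle^2$, so the Einstein constant is
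$$E=m_0+m_1/4.$$
Let $\rho=\frac12\sum_{\alpha>0}m_\alpha\alpha$. Then $\rho=\rho_0+\rho_\delta\,\delta$, where $\rho_0$ is the corresponding sum over the positive roots orthogonal to $\delta$, and $\rho_\delta=(2m_0+m_1)/4$.

Let $\Gamma$ be the lattice generated by $W\delta$. Since $X$ is simply connected, the maximal flat is $\mathfrak a/2\pi\Gamma$ [8, VII, §8]. For $\gamma\in\Gamma$ we have $|\gamma|^2\in\mathbb Z$, and we set
$$k(\gamma)=\dim K\gamma=\sum_{\alpha>0,\ \langle\alpha,\gamma\rangle\ne0}m_\alpha .$$
This function is subadditive, and $k(\delta)=k$. The following lemma shows that the **efficiency** $k(\gamma)/|\gamma|^2$ is maximal exactly on $W\delta$.

**Lemma 1.1:** *If $\gamma\in\Gamma$ is non-zero and not in $W\delta$, then $|\gamma|^2\ge2$ and $k(\gamma)\le k|\gamma|^2-3$.*

*Proof:* In rank one, $\gamma=n\delta$ with $|n|\ge2$ and $k(\gamma)=k$, so the claim is clear. In higher rank there is a root $\alpha\ne\delta/2$ with $\langle\alpha,\delta\rangle=\frac12$. The three roots $\alpha$, $\delta-\alpha$, $\delta$ show that $k\ge3$.

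Write $\gamma=\delta_1+\cdots+\delta_n$ with $\delta_i\in W\delta$ and $n\ge2$ minimal. If $\langle\delta_i,\delta_j\rangle<0$, then $\delta_i+\delta_j$ is zero or lies in $W\delta$, contrary to minimality. Hence $|\gamma|^2\ge n$, while $k(\gamma)\le nk$. If $|\gamma|^2\ge n+1$, we are done.

Otherwise the $\delta_i$ are orthogonal, and it suffices to prove $k(\delta_1+\delta_2)\le 2k-3$. We may take $\delta_1=\delta$. An irreducible root system is not contained in two hyperplanes [10, Lemma 1.1], so some root $\alpha$ has $\langle\alpha,\delta\rangle=\frac12$ and $\langle\alpha,\delta_2\rangle=\pm\frac12$. The distinct roots $\alpha$ and $\delta-\alpha$ are both counted in $k(\delta)$ and, up to sign, in $k(\delta_2)$. One of them is orthogonal to $\delta+\delta_2$. Thus $k(\delta)+k(\delta_2)-k(\delta+\delta_2)\ge3$. ∎

Let $G_0$ be the centralizer of $\delta$ in $G$, and let $X_0$ be the $G_0$-orbit of the base point. It is a compact totally geodesic symmetric subspace of dimension $d_0=d-k$. Its tangent space $\mathfrak p_0$ is the normal space to $K\delta$ at $\delta$. It has the same maximal flat as $X$, and its roots are those orthogonal to $\delta$. Locally $X_0=\mathbb R\delta\times X'$.

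**Definition 1.2:** *We write $v$ for the volume of the orbit $K\delta\subset\mathfrak p$, and set*
$$\mathcal S=E\dim X'-{\rm scal}(X'),\qquad b=\frac{1}{\pi^2}\Bigl(\mathcal S-\frac{k(k-1)}4\Bigr)+\rho_\delta^2-\frac{\mathcal S+(k+1)E}{6}.$$

The number $\mathcal S$ is rational, since inner products of roots are rational.

## 2. Weyl polynomials and the heat trace

Let $\Lambda$ be the lattice dual to $\Gamma$, and $\Lambda^+$ its set of dominant elements. By the Cartan–Helgason theorem, $L^2(X)=\bigoplus_{\mu\in\Lambda^+}V_\mu$. The operator $H=\Delta+|\rho|^2$ acts on $V_\mu$ by $|\lambda|^2$, where $\lambda=\mu+\rho$. We write $P(\lambda)=\dim V_\mu$.

The same description holds for any compact connected symmetric space, with the lattice read from its maximal flat [14]. In particular it holds for $X_0$, with the same $\Lambda$. We write $H_0$ and $P_0$ for the corresponding objects on $X_0$.

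Put
$$\Theta(w)={\rm Tr}\,e^{-H/w}\qquad({\rm Re}\,w>0),$$
and write $T={\rm Im}\,w$. The symbol $\sim$ means that suitable finite truncations have error $O(T^{-N})$ for any given $N$, as $T\to+\infty$.

**Lemma 2.1:** *For each $n=|\gamma|^2$, $\gamma\in\Gamma$, there is a formal series $A_n(w)$ in descending powers of $w^{1/2}$, of degree at most $\frac12\max_{|\gamma|^2=n}(d+k(\gamma))$, with the following properties.*

1) *For $0<\eta_1<\eta_2$, uniformly in $\eta_1\log T\le{\rm Re}\,w\le\eta_2\log T$,*
$$\Theta(w)\sim\sum_nA_n(w)e^{-\pi^2nw}.$$

2) *If $\psi\in C_c^\infty(\mathbb R)$ is even, equals $1$ near $\pi\sqrt n$, and vanishes near $\pi\sqrt{n'}$ for all other $n'$, then*
$${\rm Tr}\,\psi(\sqrt H/T)e^{iH/T}\sim A_n(iT)e^{-i\pi^2nT}.$$

3) *$A_0(w)$ is the small-time expansion of ${\rm Tr}\,e^{-tH}$ at $t=1/w$.*

*For $n=0$ and $\psi$ of small support, (2) and (3) hold on any closed manifold, with a differential operator inserted in both traces.*

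*Proof:* We use the following from [5]. The tempered distribution $U(\sigma)={\rm Tr}\cos(\sigma\sqrt H)$ is smooth except at $0$ and at plus or minus the lengths of closed geodesics. At $0$ it has a classical conormal singularity, also when a differential operator is inserted. Suppose that the fixed set of the time-$\sigma_0$ geodesic flow on the unit tangent bundle is clean, of dimension at most $e$. Then the singularity at $\sigma_0$ is conormal, and its symbol is a finite sum of classical symbols of order at most $(e-1)/2$.

On $X$ the fixed set at time $2\pi\sqrt n$ is a finite union of $G$-orbits, of dimensions $d+k(\gamma)$ with $|\gamma|^2=n$. Every Jacobi field is the restriction of a Killing field plus a parallel field multiplied by the arc length. The periodic Jacobi fields are therefore those tangent to the orbit, so the fixed set is clean.

We have
$$\Theta(w)=(w/4\pi)^{1/2}\langle U,e^{-w\sigma^2/4}\rangle .$$
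Apply a partition of unity in $\sigma$.

- The region $|\sigma|\ge R$ contributes $O(T^{C-\eta_1R^2/4})$, with $C$ independent of $R$.
- A compact region free of singular points, and not containing $0$, contributes $O(T^{-\infty})$ by integration by parts.
- Near $\sigma_0=2\pi\sqrt n>0$, use $(\sigma^2-\sigma_0^2)/4$ as coordinate. The contribution is $w^{1/2}e^{-\pi^2nw}$ times the Laplace transform of a conormal distribution. Transforming its homogeneous terms gives $A_n$ and the degree bound.
- Near $0$, pairing the homogeneous terms with the Gaussian gives $A_0$. For positive $w$ the same calculation gives the heat expansion.

This proves (1) and (3).

For (2), the Gaussian kernel is replaced by the Fourier transform of $\psi(\xi/T)e^{i\xi^2/T}$. By stationary phase, this is
$$\psi(\sigma/2)(iT/4\pi)^{1/2}e^{-iT\sigma^2/4}+O(T^{-\infty})$$
wherever $\psi(\sigma/2)$ is locally constant. Elsewhere it has the same non-stationary phase and $U$ is smooth. So exactly the term $A_n$ survives. The last assertion is proved in the same way. ∎

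**Lemma 2.2:** *Let $a\in C_c^\infty(\mathfrak a)$ be $W$-invariant, and extend it to a $K$-invariant function on $\mathfrak p$. Then*
$$\sum_\lambda P(\lambda)a(\lambda/T)=\Bigl(\frac T{2\pi}\Bigr)^d\Bigl({\rm vol}(X)\int_{\mathfrak p}a+o(1)\Bigr).$$
*If $a$ vanishes near $\pi\Gamma$, then $\sum_\lambda P(\lambda)a(\lambda/T)e^{i|\lambda|^2/T}=O(T^{-\infty})$.*

*Proof:* Each $W$-invariant polynomial in $\lambda$ is the eigenvalue of an invariant differential operator [9, II], and $a$ is a smooth function of the basic invariants [13]. By the functional calculus for commuting operators ([3], [4, Ch. 8]), $a(\lambda/T)$ is the eigenvalue of a semiclassical pseudodifferential operator with parameter $1/T$. Its principal symbol is $a$, and it is microsupported in the $G$-saturation of ${\rm supp}\,a$. The first claim is the usual formula for its trace.

The operator $e^{iH/T}$ quantizes the geodesic flow for time $-2$. The fixed covectors of this map are the conjugates of $\pi\Gamma$. If the microsupport contains none of them, the trace of the product is $O(T^{-\infty})$ by non-stationary phase. ∎

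**Proposition 2.3:** *There is a constant $c$ with $|c|=\pi^{k/2}v$ such that*
$$A_1(w)/A_0(w)=c\,w^{k/2}\bigl(1+b/w+O(w^{-3/2})\bigr).$$

*Proof:* It suffices to compute $A_1(iT)$ along one sequence $T\to\infty$. We take $u=\pi T\in\rho_\delta+2\mathbb Z$. Let $\chi$ be an even cutoff, equal to $1$ near $0$ and supported in a small interval $(-\epsilon,\epsilon)$. Put
$$a(\xi)=\sum_{\delta'\in W\delta}\chi(|\xi-\pi\delta'|).$$
By Lemma 1.1, the only points of $\pi\Gamma$ of norm $\pi$ are those of $\pi W\delta$. So Lemmas 2.1(2) and 2.2 give
$$A_1(iT)e^{-i\pi^2T}\sim\sum_\lambda P(\lambda)\chi(|y|/T)e^{i|\lambda|^2/T},\qquad y=\lambda-u\delta.$$

Since $2\delta\in\Lambda$, we have $y\in\rho_0+\Lambda$. For $|y|<\epsilon T$, the only dominance conditions are those for roots orthogonal to $\delta$. Thus $y$ runs over the spectral parameters of $X_0$. Moreover,
$$|\lambda|^2/T=|y|^2/T+2\pi\langle\lambda,\delta\rangle-\pi^2T,\qquad \langle\lambda,\delta\rangle\in\rho_\delta+\mathbb Z.$$

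Now apply Weyl's dimension formula for $G$. Write the half-sum of the positive roots of $G$ as $\rho+\rho_M$, where $\rho_M$ comes from the roots vanishing on $\mathfrak a$. The roots of $G$ orthogonal to $\delta$ are those of $G_0$, and their factors give $P_0(y)$. There remain $k$ positive roots $\beta$. Hence $P(\lambda)=P_0(y)F(y)$, where, for some constant $c'>0$,
$$F(y)=c'u^k\prod_\beta\Bigl(1+\frac{\langle y+\rho_M,\beta\rangle}{u\langle\delta,\beta\rangle}\Bigr)=c'u^k\sum_{j=0}^k u^{-j}F_j(y).$$
Each $F_j$ is a polynomial in the infinitesimal character $y+\rho_M$, invariant under the Weyl group of $G_0$. It therefore acts on $X_0$ as a differential operator of order at most $j$. By the last assertion of Lemma 2.1, $A_1(iT)$ is $e^{2\pi i\rho_\delta}$ times the small-time expansion of ${\rm Tr}(Fe^{-tH_0})$, evaluated at $t=1/w$, $w=iT$.

We compute this expansion relative to $c'u^k{\rm vol}(X_0)(4\pi t)^{-d_0/2}$. The term $j=0$ gives
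$$1+t\bigl({\rm scal}(X_0)/6-|\rho_0|^2\bigr)+O(t^2).$$
A term with $j\ge3$ is $O(u^{-j}t^{-j/2})=O(T^{-3/2})$.

For $j=1$, the sum of those $\beta$ having a given value of $\langle\delta,\beta\rangle$ is orthogonal to the roots of $G_0$, and hence to $\rho_M$. Together with the symmetry $\alpha\mapsto\delta-\alpha$, this gives $F_1=k\langle y,\delta\rangle$. This operator is a derivative along the line in the local splitting $X_0=\mathbb R\delta\times X'$, so its heat expansion vanishes identically.

For $j=2$, write $y=y_0\delta+y'$ with $y'\perp\delta$. The quadratic part of $F_2$ is
$$\frac{k(k-1)}2y_0^2-2\sum_{\langle\alpha,\delta\rangle=1/2}m_\alpha\langle\alpha,y'\rangle^2
=\frac{k(k-1)}2y_0^2-2\bigl(E|y'|^2-{\rm Ric}_{X'}(y',y')\bigr).$$
The leading heat coefficient is the mean of this symbol for the Gaussian on $\mathfrak p_0$ of variance $1/2t$. That mean is $t^{-1}(k(k-1)/4-\mathcal S)$. Since $u^2=-\pi^2w^2$, the term $j=2$ contributes
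$$\frac{\mathcal S-k(k-1)/4}{\pi^2w}+O(T^{-3/2}).$$

Finally we divide by
$$A_0={\rm vol}(X)(4\pi t)^{-d/2}\bigl(1+t({\rm scal}(X)/6-|\rho|^2)+O(t^2)\bigr).$$
We have ${\rm scal}(X)-{\rm scal}(X_0)=\mathcal S+(k+1)E$ and $|\rho|^2-|\rho_0|^2=\rho_\delta^2$. So the coefficient of $1/w$ is $b$.

To find $|c|$, compute $\sum P(\lambda)a(\lambda/T)$ by Lemma 2.2 and also by Weyl's law on $X_0$. On the support of $\chi$ we have $F=c'u^k(1+O(\epsilon))$. A tubular neighborhood of $K\pi\delta$ gives
$$\int_{\mathfrak p}a=\pi^kv\,(1+O(\epsilon))\int_{\mathfrak p_0}\chi(|y|)\,dy .$$
Letting $\epsilon\to0$, we get $c'{\rm vol}(X_0)=(2\pi)^{-k}v\,{\rm vol}(X)$. The leading term of $A_1/A_0$ therefore has modulus
$$(2\pi)^{-k}v\,(\pi T)^k(4\pi/T)^{k/2}=\pi^{k/2}v\,T^{k/2}.\qquad∎$$

**Corollary 2.4:** *Fix $R$ and $\eta_2$. In the region $\frac k{2\pi^2}\log|w|-R\le{\rm Re}\,w\le\eta_2\log|w|$, with $T$ large, $\Theta(w)$ is a non-vanishing holomorphic function times*
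$$1+c\,w^{k/2}e^{-\pi^2w}(1+b/w)+O(|w|^{-3/2}).$$

*Proof:* Divide the expansion in Lemma 2.1(1) by the sum of the first two terms of $A_0$. In this region $w^{k/2}e^{-\pi^2w}$ is bounded. By Lemma 1.1, a term with $n\ge2$ is therefore $O(|w|^{(kn-3)/2}|e^{-\pi^2nw}|)=O(|w|^{-3/2})$. ∎

## 3. Separating the irreducible spaces

We write ${\rm Cat}_n=\binom{2n}n/(n+1)$. Degrees of homogeneous projective varieties are given by Weyl's formula and are collected in [7]. Real Grassmannians are understood to be oriented.

**Lemma 3.1:** *Suppose $m_0=1$, and write $k=2\nu+1$. Let $Y$ be the closed $K_{\mathbb C}$-orbit in $\mathbb P(\mathfrak p^+)$ if $X$ is Hermitian, and in $\mathbb P(\mathfrak p_{\mathbb C})$ otherwise. Set $D=\deg Y$ in the first case and $D=\frac12\deg Y$ in the second. Then $v=2\pi^{\nu+1}D/\nu!$.*

*Proof:* Let $\delta'\in\mathfrak p$ be a unit vector spanning the root space of $\delta$. Then $\delta$, $\delta'$ and $J=[\delta,\delta']\in\mathfrak k$ span a copy of $\mathfrak{su}(2)$, in which they are conjugate. The eigenvalues of ${\rm ad}\,J$ thus lie in $\{0,\pm i/2,\pm i\}$. After a choice of sign for $\delta'$, the eigenspaces for $\pm i$ are spanned by $z=(\delta+i\delta')/\sqrt2$ and $\bar z$.

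The line $[z]$ is fixed by a parabolic subgroup of $K_{\mathbb C}$, so we may take $Y=K[z]$. Its tangent space at $[z]$ lies in one of the eigenspaces for $\pm i/2$. That eigenspace is isotropic and orthogonal to $z$ and $\bar z$. Consequently $\sqrt2\,{\rm Re}$ is a Riemannian covering from the unit circle bundle $Kz$ over $Y$ onto $K\delta$. In particular $\dim Y=\nu$.

The real and imaginary parts of a point of $Kz$ span a plane of curvature $1$. Hence the fiber over $\delta$ is contained in $\{z,\bar z\}$. It contains $\bar z$ exactly when $\mathfrak p_{\mathbb C}$ is irreducible, that is, when $X$ is not Hermitian. Finally, ${\rm vol}(Kz)=2\pi\cdot\pi^\nu\deg Y/\nu!$. ∎

**Proposition 3.2:** *Normalized irreducible simply connected compact symmetric spaces with the same $k$, $v$ and $b$ are isometric.*

*Proof:* As $\pi^2$ is irrational, $k$ and $b$ determine both $\mathcal S$ and
$$12\rho_\delta^2-2(k+1)E=\tfrac14k(k-2)+\tfrac34m_0(m_0-2).$$
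Since $m_0\ge1$, they determine $m_0$ and $m_1$. We go through the tables of restricted roots [8, X] according to the value of $m_0$.

**The case $m_0\ge3$.** If $m_1=0$, then $X=S^{m_0+1}$. Otherwise there are four possibilities.

- If $m_0=3$, then $X$ is a Grassmannian ${\rm Gr}_p(\mathbb H^{p+q})$, with $m_1=4(p+q-2)$ and $\mathcal S=8(p-1)(q-1)$.
- If $m_0=4$, then $X={\rm SU}(2n)/{\rm Sp}(n)$, with $m_1=8(n-2)$.
- If $m_0=7$, then $X$ is the Cayley plane.
- If $m_0=8$, then $X=E_6/F_4$.

In each case $X$ is determined.

**The case $m_0=2$.** Here $X$ is a simple Lie group, and $k=2(2h-3)$, where $h$ is the dual Coxeter number. The orbit $K\delta$ is the adjoint variety. On the root plane of $\alpha$, the Riemannian and symplectic area elements differ by the factor $\langle\alpha,\delta\rangle$, and the product of these factors depends only on $k$. So $k$ and $v$ determine the degree of the adjoint variety.

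For ${\rm Spin}(h+2)$, ${\rm SU}(h)$ and ${\rm Sp}(h-1)$, this degree is respectively
$$4\,{\rm Cat}_{h-1},\qquad h\,{\rm Cat}_{h-1},\qquad 2^{2h-3}.$$
These numbers are strictly increasing when $h\ge5$. For $h\le4$, the only coincidences come from ${\rm SU}(2)={\rm Sp}(1)$, ${\rm Spin}(5)={\rm Sp}(2)$ and ${\rm Spin}(6)={\rm SU}(4)$.

For $G_2,F_4,E_6,E_7,E_8$ we have $h=4,9,12,18,30$, and the degrees are
$$18,\quad 4992,\quad 151164,\quad 141430680,\quad 126937516885200.$$
Each is less than $4\,{\rm Cat}_{h-1}$.

**The case $m_0=1$.** If $\nu=0$, then $X=S^2$, so assume $\nu\ge1$. We know $\nu$, $D$, and $\tau=\nu^2-2\mathcal S$. We have $E=1+\nu/2$. The number $\mathcal S$ is the sum of $(E-E_j)d_j$ over the factors of $X'$, where $E_j$ and $d_j$ are their Einstein constants and dimensions.

For the classical spaces this gives the following table. Here $0\le x\le y$ and $x+y=\nu$, $Q^n$ is the quadric, and $v_2$ is the Veronese embedding. In row 2, $Y=Q^y$ if $x=0$.

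| | $X$ | $X'$ (locally) | $\tau$ | $Y$ | $D$ |
|---|---|---|---|---|---|
| 1 | ${\rm Gr}_{x+1}(\mathbb C^{\nu+2})$ | ${\rm Gr}_x(\mathbb C^\nu)$ | $(y-x)^2$ | $\mathbb P^x\times\mathbb P^y$ | $\binom\nu x$ |
| 2 | ${\rm Gr}_{x+2}(\mathbb R^{\nu+4})$ | $S^2\times{\rm Gr}_x(\mathbb R^\nu)$ | $(y-x)^2-2\nu$ | $Q^x\times Q^y$ | $2\binom\nu x$ |
| 3 | ${\rm Sp}(\nu+1)/{\rm U}(\nu+1)$ | ${\rm Sp}(\nu)/{\rm U}(\nu)$ | $-\nu$ | $v_2(\mathbb P^\nu)$ | $2^\nu$ |
| 4 | ${\rm SU}(\nu+2)/{\rm SO}(\nu+2)$ | $\mathbb R\times{\rm SU}(\nu)/{\rm SO}(\nu)$ | $-2\nu$ | $v_2(Q^\nu)$ | $2^\nu$ |
| 5 | ${\rm SO}(\nu+4)/{\rm U}(\frac\nu2+2)$ | ${\rm SO}(\nu)/{\rm U}(\frac\nu2)$ | $2\nu$ | ${\rm Gr}_2(\mathbb C^{\nu/2+2})$ | ${\rm Cat}_{\nu/2}$ |

Within a row, $\nu$ and $\tau$ determine $X$. Rows 3 and 4 are separated by $\tau$ from each other and from rows 1 and 5. Five comparisons remain.

*Row 2 with rows 3 and 4.* For $\nu\ge3$ we have $2\binom\nu x<2^\nu$. For $\nu\le2$, equality of $\tau$ leaves only ${\rm Gr}_2(\mathbb R^5)={\rm Sp}(2)/{\rm U}(2)$ and ${\rm Gr}_3(\mathbb R^6)={\rm SU}(4)/{\rm SO}(4)$.

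*Row 2 with row 1.* Let $j=y-x$ in row 2 and $j'=y'-x'$ in row 1, so that $j^2=j'^2+2\nu$. Using $(1-z)/(1+z)\le e^{-2z}$, we get
$$\binom\nu x\Big/\binom\nu{x'}=\prod_{i=j'+1,\,j'+3,\ldots,\,j-1}\frac{\nu+1-i}{\nu+1+i}\le e^{-\nu/(\nu+1)}.$$
This is less than $\frac12$ for $\nu\ge3$, so the values of $D$ differ. The only other solution is ${\rm Gr}_2(\mathbb R^6)={\rm Gr}_2(\mathbb C^4)$.

*Row 5 with rows 1 and 2.* Now $\nu$ is even. With $y-x=2i$,
$$\binom\nu x\Big/\binom\nu{\nu/2}=\prod_{l=1}^i\Bigl(1-\frac i{\nu/2+l}\Bigr)\ge(1-2i/\nu)^i .$$
For row 1, equality of $\tau$ gives $\nu=2i^2$. If $i\ge2$, the bound is at least $\frac14>1/(\nu/2+1)$, so the values of $D$ differ. If $i=1$, we have $\mathbb{CP}^3={\rm SO}(6)/{\rm U}(3)$.

For row 2, equality of $\tau$ gives $\nu=i^2$ with $i$ even. If $i\ge4$, twice the bound is at least $\frac18>1/(\nu/2+1)$, so again the values of $D$ differ. If $i=2$, we have ${\rm Gr}_2(\mathbb R^8)={\rm SO}(8)/{\rm U}(4)$.

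The exceptional spaces with $m_0=1$ are as follows.

| $X$ | $\nu$ | $X'$ (locally) | $\mathcal S$ | $\tau$ |
|---|---|---|---|---|
| G | 2 | $S^2$ of curvature $1/3$ | $10/3$ | $-8/3$ |
| FI | 7 | ${\rm Sp}(3)/{\rm U}(3)$ | 30 | $-11$ |
| EI | 10 | ${\rm SU}(6)/{\rm SO}(6)$ | 60 | $-20$ |
| EII | 10 | ${\rm Gr}_3(\mathbb C^6)$ | 54 | $-8$ |
| EIII | 10 | $\mathbb{CP}^5$ | 30 | 40 |
| EV | 16 | ${\rm Gr}_6(\mathbb R^{12})$ | 144 | $-32$ |
| EVI | 16 | ${\rm SO}(12)/{\rm U}(6)$ | 120 | 16 |
| EVII | 16 | ${\rm Gr}_2(\mathbb R^{12})$ | 80 | 96 |
| EVIII | 28 | EV | 420 | $-56$ |
| EIX | 28 | EVII | 324 | 136 |

The pairs $(\nu,\tau)$ are distinct, and only four of them also occur in the classical table. The spaces EI, EV and EVIII match row 4, and also row 2 with $x=y$. The space EVI matches row 1 with $x=6$. These are separated by $D$. Below, $\mathbb S_n$ denotes the spinor variety of ${\rm Spin}(2n)$.

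| $X$ | $Y$ | $D$ | classical values of $D$ |
|---|---|---|---|
| EI | Lagrangian subspaces of $\mathbb C^8$ | 384 | $504,\ 2^{10}$ |
| EV | ${\rm Gr}_4(\mathbb C^8)$ | 12012 | $25740,\ 2^{16}$ |
| EVIII | $\mathbb S_8$ | 11589240 | $80233200,\ 2^{28}$ |
| EVI | $\mathbb S_6\times\mathbb P^1$ | 2288 | 8008 |

This completes the proof. ∎

## 4. The main theorem

**Proposition 4.1:** *Let $X_1,\ldots,X_r$ be pairwise non-isometric irreducible simply connected compact symmetric spaces, with arbitrary scalings. If $\prod_i Z_{X_i}(t)^{n_i}=1$ for integers $n_i$ and all $t>0$, then every $n_i$ is zero.*

*Proof:* Discard the factors with $n_i=0$, and suppose that some remain. The relation continues to ${\rm Re}\,t>0$. So at each point of this half-plane, the orders of vanishing of the $Z_{X_i}$, weighted by the $n_i$, add up to zero.

Let $\kappa_i$ be the maximal curvature of $X_i$. Let $k_i,v_i,b_i,c_i,\Theta_i$ refer to its normalization. The zeros of $Z_{X_i}(1/w)$ are those of $\Theta_i(w/\kappa_i)$. Put
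$$L_i=\pi^2/\kappa_i,\qquad \eta=\max_i\frac{k_i}{2L_i},\qquad \zeta=w-\eta\log w,$$
and let $I$ be the set of indices attaining the maximum. We use $\zeta$ as a coordinate in a half-strip $|{\rm Re}\,\zeta|\le R$, ${\rm Im}\,\zeta\gg0$, where $R$ is large.

If $i\notin I$, then $w^{k_i/2}e^{-L_iw}\to0$ in the half-strip. By Corollary 2.4, $Z_{X_i}$ has no zeros there. If $i\in I$, its zeros there are those of a holomorphic function of the form
$$1+u_ie^{-L_i\zeta}(1+\kappa_ib_i/\zeta)+O(|\zeta|^{-3/2}),\qquad u_i=c_i\kappa_i^{-k_i/2}.$$

Let $\Pi_i$ be the set of solutions of $u_ie^{-L_i\zeta}=-1$. It is an arithmetic progression with difference $2\pi\sqrt{-1}/L_i$, lying on the line ${\rm Re}\,\zeta=r_i=L_i^{-1}\log|u_i|$. We take $R>\max|r_i|$. By Rouché's theorem, the zeros high in the strip are simple, and there is one near each $\zeta_0\in\Pi_i$. It lies at
$$\zeta_0+\beta_i/\zeta_0+O(|\zeta_0|^{-3/2}),\qquad \beta_i=\kappa_ib_i/L_i. \tag{4.1.1}$$

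For $i\in I$ we have $L_i=k_i/2\eta$. Hence all the $\Pi_i$ are invariant under translation by $\omega=4\pi\eta\sqrt{-1}$, and $\Pi_i$ has $k_i$ points in each period.

Fix $\zeta_0$, and consider the zeros near $\zeta_0+N\omega$ as $N\to\infty$. By (4.1.1), zeros belonging to different values of $\beta_i$ are eventually distinct. Therefore, for every $\beta$ and every $\zeta_0$,
$$\sum_{i\in I,\ \beta_i=\beta,\ \zeta_0\in\Pi_i}n_i=0. \tag{4.1.2}$$

Choose $j\in I$ with $L_j$ minimal, and take $\beta=\beta_j$. Multiply (4.1.2) by $e^{-L_j\zeta_0}$ and sum over one period of the line ${\rm Re}\,\zeta_0=r_j$. Only indices with $r_i=r_j$ and $\beta_i=\beta_j$ occur.

If $L_i>L_j$, the contribution of $i$ is a multiple of
$$\sum_{l=0}^{k_i-1}e^{-2\pi\sqrt{-1}\,lk_j/k_i},$$
which vanishes because $0<k_j<k_i$.

If $L_i=L_j$, then $\kappa_i=\kappa_j$ and $k_i=k_j$. The equalities $r_i=r_j$ and $\beta_i=\beta_j$ then give $v_i=v_j$ and $b_i=b_j$. By Proposition 3.2, $i=j$.

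The whole sum is therefore $-n_jk_j/u_j$. This is non-zero, a contradiction. ∎

**Theorem 4.2:** *Two simply connected compact symmetric spaces with the same Laplace spectrum are isometric.*

*Proof:* Each is a Riemannian product of irreducible simply connected compact symmetric spaces, and the heat trace is multiplicative. By Proposition 4.1, each isometry class of irreducible spaces occurs equally often in the two products. ∎

## 5. Isospectral Lie groups

Throughout this section $q=e^{-t}$. We first show that without simple connectivity the spectrum need not determine even the local geometry. The determinant factorization below is classical. A companion of it for dimension data was used by An, Yu and Yu [1] to construct isospectral quotients of ${\rm SU}(4m+2)$.

**Theorem 5.1:** *For every $m\ge1$, the groups ${\rm U}(2m+1)$ and ${\rm Sp}(m)\times{\rm SO}(2m+2)$ carry isospectral bi-invariant metrics.*

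*Proof:* On each of the three classical groups, choose the metric for which the standard coordinates on weights are orthonormal. The representation of highest weight $\mu$ contributes the eigenvalue $|\mu+\rho|^2-|\rho|^2$, with multiplicity the square of its degree. In all three cases $\mu+\rho$ runs over the regular dominant integer vectors.

Put $M_j=\sum_{n\in\mathbb Z}n^jq^{n^2}$. Apply Weyl's formula, sum over the Weyl group, and expand the squared Vandermonde determinants. Up to a constant and a power of $q$, the heat traces of ${\rm U}(2m+1)$, ${\rm SO}(2m+2)$ and ${\rm Sp}(m)$ are respectively
$$\det(M_{i+j})_{0\le i,j\le 2m},\qquad \det(M_{2i+2j})_{0\le i,j\le m},\qquad \det(M_{2i+2j+2})_{0\le i,j<m}.$$
Since $M_j=0$ for odd $j$, the first determinant is the product of the other two. Every heat trace of a connected manifold tends to $1$ as $t\to\infty$, so the constants and the powers of $q$ agree as well. ∎

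The two groups have different Lie algebras, and only the second is semisimple. For a failure of uniqueness on a single semisimple group we use the construction of [10, §5].

Identify the center of ${\rm SU}(2)^6$ and its character group with $\mathbb F_2^6$. For a subspace $C$ of characters, put $G_C={\rm SU}(2)^6/C^\perp$. Let $G_C(r)$ denote this group with all six spheres of radius $r$. Sorting representations by central character gives
$$Z_{G_C(1)}=\sum_{x\in C}Z_{\rm odd}^{\,6-|x|}Z_{\rm even}^{\,|x|}.$$
Here $|x|$ is the number of non-zero coordinates, and $Z_{\rm odd}$ and $Z_{\rm even}$ are the sums of $n^2q^{n^2-1}$ over odd and even $n>0$. Take
$$C=\langle110000,\,001100,\,000011\rangle,\qquad C'=\langle110000,\,101000,\,111111\rangle .$$
Each has $1,3,3,1$ vectors of weights $0,2,4,6$. So $G_C(r)$ and $G_{C'}(r)$ are isospectral for every $r$. The vectors of weight $2$ have disjoint supports in $C$ but not in $C'$, so no permutation of coordinates carries $C$ to $C'$.

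**Theorem 5.2:** *There is a compact connected semisimple Lie group with two bi-invariant metrics that are isospectral and not isometric.*

*Proof:* The spaces $G_C(1)\times G_{C'}(2)$ and $G_C(2)\times G_{C'}(1)$ are the same Lie group with two bi-invariant metrics, and they are isospectral.

An isometry between them would lift to their universal covers, where it would permute the six spheres of radius $1$. The antipodal map of a sphere commutes with all of its isometries. The resulting permutation would therefore carry $C^\perp$ to $C'^\perp$, and hence $C$ to $C'$, which is impossible. ∎
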